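\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\ave}[1]{\langle #1 \rangle}
\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{The range of exponents in local $Tb$ theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{42B20 (Primary); 30E20, 60G42 (Secondary)}
\keywords{Calder\'on--Zygmund operator, local $Tb$ theorem, upper doubling measure, Cauchy transform}

\begin{document}

\begin{abstract}
We determine how much integrability of $Tb^1_Q$ and $T^*b^2_Q$ is needed in a local $Tb$ theorem with test functions $b^1_Q\in L^p$ and $b^2_Q\in L^q$. If $1/p+1/q\le 1$, none is needed: for every upper doubling measure, a bound outside a small fraction of $Q$ is enough. If $1/p+1/q>1$, no amount suffices: on $\R^n$ there are Calder\'on--Zygmund operators of arbitrarily large norm for which both functions are everywhere bounded by one. For operators with a qualitatively bounded kernel, the dual exponents of Hyt\"onen and Nazarov are necessary as well as sufficient in the second range. For the Cauchy transform, testing in measure suffices for every $p>1$.
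\end{abstract}

\maketitle

\section{Introduction}
A local $Tb$ theorem bounds the norm of a Calder\'on--Zygmund operator $T$ through the action of $T$ and $T^*$ on non-degenerate functions $b^1_Q$ and $b^2_Q$, one pair for each cube $Q$. In the original theorem of Christ \cite{Ch}, and in its non-homogeneous version by Nazarov, Treil and Volberg \cite{NTVa}, the test functions are uniformly bounded. Auscher, Hofmann, Muscalu, Tao and Thiele \cite{AHMTT} showed for dyadic model operators that it is enough to have, with the natural normalization,
\begin{equation}\label{dual}
b^1_Q\in L^p,\qquad b^2_Q\in L^q,\qquad Tb^1_Q\in L^{q'},\qquad T^*b^2_Q\in L^{p'}.
\end{equation}
Hofmann \cite{Ho} asked for the same result for standard kernels. Auscher and Yang \cite{AY} obtained it when $1/p+1/q\le1$; see also Auscher and Routin \cite{AR}. Hyt\"onen and Martikainen \cite{HMb} treated bounded test functions for upper doubling measures and $L^2$ test functions for doubling measures. They work with an arbitrary $L^2$ bounded operator, seek a quantitative bound for its norm, and point to $1/p+1/q>1$ as the outstanding case.

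Much has been proved since. Lacey and Martikainen \cite{LM} settled $p=q=2$ for power bounded measures. Hyt\"onen and Nazarov \cite{HN} reached all $p,q\in(1,\infty)$ for the Lebesgue measure, assuming that the kernel is qualitatively bounded and that the last two conditions in \eqref{dual} hold on $2Q$. Martikainen, Mourgoglou and Tolsa \cite{MMT} replaced $2Q$ by $Q$ for some exponents, for antisymmetric kernels and power bounded measures. Very recently Merlo, Mourgoglou and Puliatti \cite{MMP} removed the antisymmetry. It is also shown in \cite{HN} and \cite{MMP} that a bound in measure suffices if one tests the \emph{maximal truncations} of $T$ and $T^*$. When the operator itself is tested, all these $L^p$ results keep the dual exponents. For $1/p+1/q>1$ these exponents ask more of $Tb^1_Q$ than the boundedness of $T$ would give, so it is natural to ask which conditions are really required.

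We answer this question. In the framework of \cite{HMb}, the local $Tb$ theorem holds if and only if $1/p+1/q\le1$, and the integrability of $Tb^1_Q$ and $T^*b^2_Q$ plays no role. In this range it is enough that they be bounded outside a small fraction of $Q$, for any upper doubling measure. Outside this range it is not enough that they be bounded on the whole space, even for the Lebesgue measure on the line. In particular, the qualitative assumption on the kernel in \cite{HN} cannot be replaced by the qualitative $L^2$ boundedness of $T$. If that assumption is kept, then neither dual exponent can be lowered when $1/p+1/q>1$, however much the other is raised. Finally, we show that the Cauchy transform escapes these counterexamples. We do not address whether $2Q$ can be replaced by $Q$ in the theorem of \cite{HN}.

The positive results rest on a local $Tb$ theorem with the exponents \eqref{dual} for upper doubling measures, a setting not covered in \cite{MMP}. We deduce it from the $T1$ theorem of \cite{HMa}, by cutting the scales into boundedly many ranges on which the test functions look like constants. The suppressed kernels come from \cite{NTVb}, and the Cotlar inequality is that of \cite{HN, MMT}. The passage to testing in measure combines a splitting in the manner of Kadec and Pe\l czy\'nski \cite{KP} with an absorption argument as in \cite{HN}. The counterexample is a sum of paraproducts, whose test functions follow a version of the gambler's doubling strategy. They play the part of Serrin's pathological solutions \cite{Se} in elliptic theory. For the Cauchy transform we use a resolvent, in the spirit of Murai \cite{Mu}, and the similarity principle of Bers and Vekua \cite{Ve}.

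\section{Definitions and the main results}
\subsection{Measures and operators}
On $\R^n$ we use the maximum norm. Thus $Q(x,r)=\{y:|x-y|<r\}$ is a cube of side length $\ell(Q)=2r$. Throughout, $\mu$ is an \emph{upper doubling} measure without atoms. This means that $\mu(Q(x,r))\le\lambda(x,r)$, where $\lambda>0$ is non-decreasing in $r$ and $\lambda(x,2r)\le C_\lambda\lambda(x,r)$. As explained in \cite{HMb}, one may assume that $\lambda(x,r)\le C_\lambda\lambda(y,r)$ for $|x-y|\le r$.

A kernel $K$ is \emph{standard} if $|K(x,y)|\le C/\lambda(x,|x-y|)$ and, for some $\alpha\in(0,1]$,
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le \frac{C|x-x'|^\alpha}{|x-y|^\alpha\lambda(x,|x-y|)}
\]
whenever $|x-y|\ge2|x-x'|$. A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(\mu)$ such that $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ off the support of $f$. It extends to $L^t(\mu)$ for $1<t<\infty$, and $T^*$ is its transpose for the pairing $\ave{f,g}=\int fg\,d\mu$. We say that $T$ \emph{has a bounded kernel} if $K$ is bounded and the integral formula holds also on the support of $f$. No estimate will depend on $\|K\|_\infty$.

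\subsection{Test functions}
An \emph{$L^p$ test function} on $Q$ with constant $B$ is a function $b$, vanishing outside $Q$, with
\[
\int b\,d\mu=\mu(Q),\qquad \|b\|_p\le B\mu(Q)^{1/p}.
\]
A \emph{$(p,q)$ system} consists of an $L^p$ test function $b^1_Q$ and an $L^q$ test function $b^2_Q$ on every cube $Q$, all with the same constant. We always have $1<p,q<\infty$. The \emph{data} are $n,p,q,B,C_\lambda$ and the kernel constants. The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on the data; further dependence is shown by subscripts.

Our main result is the following dichotomy.

\begin{thm}\label{main}
\textup{(a)} Let $1/p+1/q\le1$. There is $\epsilon_0>0$, depending only on the data, with the following property. If $T$ is a Calder\'on--Zygmund operator and some $(p,q)$ system satisfies
\[
\mu(\{x\in Q:|Tb^1_Q(x)|+|T^*b^2_Q(x)|>\Lambda\})\le\epsilon_0\mu(Q)
\]
for all cubes $Q$, then $\|T\|\lesssim\Lambda+1$.

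\textup{(b)} Let $1/p+1/q>1$, and let $\mu$ be the Lebesgue measure on $\R^n$, $n\ge1$. There are Calder\'on--Zygmund operators $T$ and $(p,q)$ systems, all with the same data and with $\alpha=1$, such that
\[
\|Tb^1_Q\|_{L^\infty(\R^n)}+\|T^*b^2_Q\|_{L^\infty(\R^n)}\le1
\]
for all cubes $Q$, while $\|T\|$ is arbitrarily large.
\end{thm}

For bounded kernels the answer in the second range is different.

\begin{thm}\label{bounded}
Let $1/p+1/q>1$ and $1\le r,s<\infty$. Consider Calder\'on--Zygmund operators $T$ with a bounded kernel, and $(p,q)$ systems with
\[
\int_{2Q}\big(|Tb^1_Q|^r+|T^*b^2_Q|^s\big)\,d\mu\le\mu(Q)
\]
for all cubes $Q$. If $r\ge q'$ and $s\ge p'$, then $\|T\|\lesssim1$. Otherwise $\|T\|$ can be arbitrarily large with fixed data, for the Lebesgue measure in any dimension.
\end{thm}

Next, let $\varphi\ge0$ be a smooth radial function with integral one, supported in the unit disc of $\C$. Put $\varphi_t(z)=t^{-2}\varphi(z/t)$. If $\mu$ has linear growth, that is, if $\lambda(x,r)=Cr$, we write $\Ca_t$ for the truncated Cauchy transform with the convolution kernel $(\pi z)^{-1}*\varphi_t$. If these operators are uniformly bounded on $L^2(\mu)$, they converge strongly as $t\to0$ to the principal value operator $\Ca_0$; see \cite[Chapter 8]{To}.

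\begin{thm}\label{cauchy}
Let $\mu$ have linear growth, and suppose that $T=\Ca_t$, $t\ge0$, is bounded on $L^2(\mu)$. Then the assertion of Theorem \ref{main}\textup{(a)} holds for all $p,q\in(1,\infty)$.
\end{thm}

\begin{rem}
Theorems \ref{main}(b) and \ref{bounded} differ because of one step, the identity $\ave{Tf,g}=\ave{f,T^*g}$ in the proof of Lemma \ref{cotlar}. For $f\in L^p$ and $g\in L^q$ with $1/p+1/q>1$, it can fail even though both integrals converge absolutely.
\end{rem}

\section{Preliminaries}
\subsection{Maximal truncations}
We write
\[
T_tf(x)=\int_{|x-y|>t}K(x,y)f(y)\,d\mu(y),\qquad T_\#f=\sup_{t>0}|T_tf|,
\]
and
\[
\T_tf(x)=\sup_{u>t}\Big(|T_uf(x)|+\frac1{\lambda(x,u)}\int_{Q(x,u)}|f|\,d\mu\Big),\qquad \T=\T_0.
\]
The operators $\T^*_t$ and $\T^*$ are formed in the same way from $T^*$. Let $M$ be the centred maximal operator of $\mu$ over cubes, which is of weak type $(1,1)$, and let $M_tf=(M|f|^t)^{1/t}$.

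Comparing $T_uf(x)$ with $T_{4u}f(y)$ by the kernel estimates, we get
\begin{equation}\label{move}
\T_tf(x)\lesssim\T_{2t}f(y),\qquad |x-y|\le2t.
\end{equation}
If $0\le w\le\chi_Q$ has Lipschitz constant $\lesssim1/\ell(Q)$, then writing $w(y)=w(x)+(w(y)-w(x))$ for $|x-y|\le\ell(Q)$ gives
\begin{equation}\label{cut}
\T(wf)\lesssim\T f.
\end{equation}

We use two published results. The first is \cite[Theorem 1.1 and Corollary 1.1]{HLYY}, applied to $T/(\|T\|+1)$.

\begin{thm}\label{hlyy}
If $T$ is a Calder\'on--Zygmund operator, then $T$ and $T_\#$ are of weak type $(1,1)$ with norm $\lesssim\|T\|+1$. They are bounded on $L^t(\mu)$, $1<t<\infty$, with norm $\lesssim_t\|T\|+1$.
\end{thm}

\subsection{The $T1$ theorem}
The second is the main theorem of \cite{HMa} with $b_1=b_2=1$.

\begin{thm}\label{hm}
Let $T$ be a Calder\'on--Zygmund operator on a geometrically doubling metric space with an upper doubling measure $\mu$, and let $a>1$. Suppose that for every ball $U$ we have $|\ave{T\chi_U,\chi_U}|\le\Lambda\mu(aU)$ and
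\[
\inf_c\int_U|T1-c|^2\,d\mu+\inf_c\int_U|T^*1-c|^2\,d\mu\le\Lambda^2\mu(aU).
\]
Then $\|T\|\lesssim_a\Lambda+1$, the constant depending also on the geometric doubling constant.
\end{thm}

We need a form without sharp cut-offs, which follows by adding a variable.

\begin{lem}\label{t1}
Let $\nu\le\mu$, and let $S$ be the integral operator on $L^2(\nu)$ with a standard kernel $K$ such that $\sup_x\int(|K(x,y)|+|K(y,x)|)\,d\nu(y)<\infty$. If
\[
\int_Q\big(|(S-S_r)1|^2+|(S^*-S^*_r)1|^2\big)\,d\nu\le\Lambda^2\nu(20Q)
\]
for every $Q=Q(x_0,r)$, then $\|S\|\lesssim\Lambda+1$.
\end{lem}

\begin{proof}
Give $\R^n\times\R$ the metric $|x-y|+|t-u|$ and the measure $\tilde\nu=\nu\times dt$, with dominating function $2r\lambda(x,r)$. Fix $\omega\in C_c^\infty(-1,1)$ with integral one. The kernel
\[
K(x,y)\,|x-y|^{-1}\omega\big((t-u)/|x-y|\big)
\]
is standard on this space. By Schur's test it defines a bounded operator $\tilde S$, which acts as $S$ on functions independent of $t$. Testing on $f\otimes\chi_{[-R,R]}$ with $R\to\infty$ gives $\|S\|\le\|\tilde S\|$.

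Let $U$ be a ball of radius $r$, and $Q$ its projection to $\R^n$. Then $2r\nu(20Q)\le\tilde\nu(21U)$. The oscillation of $S_r1$ and $S_r^*1$ on $Q$ is $\lesssim1$. Hence the second condition of Theorem \ref{hm} holds for $\tilde S$, with $a=21$ and a constant $\lesssim\Lambda+1$.

Choose $\phi$ with $\chi_{(1-\epsilon)U}\le\phi\le\chi_U$ and Lipschitz constant $1/(\epsilon r)$. The size estimate gives $|\tilde S\phi-\phi\,(S-S_r)1|\lesssim1/\epsilon$ on $U$. Also $\tilde\nu(U\setminus(1-\epsilon)U)\le2\epsilon r\nu(Q)$. Therefore
\[
|\ave{\tilde S\chi_U,\chi_U}|\lesssim(\Lambda+\epsilon^{-1}+\epsilon^{1/2}\|\tilde S\|)\,\tilde\nu(21U).
\]
Apply Theorem \ref{hm}, and fix $\epsilon$ so small that $\|\tilde S\|$ can be absorbed.
\end{proof}

\subsection{Regular cubes and partitions of unity}
Put $\beta_0=12\cdot9^nC_\lambda^3$. A cube is \emph{doubling} if $0<\mu(8Q)\le\beta_0\mu(Q)$. Since $\beta_0>8^n$, almost every point is the centre of arbitrarily small doubling cubes. A cube is \emph{regular} if
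\[
0<\mu(4Q)\le\beta\mu(Q),\qquad \mu((1+\tau)Q\setminus Q)\le\beta\tau\mu(Q)\quad(0<\tau<1).
\]
We take $\beta$ to be a large absolute multiple of $\beta_0$. Then for every doubling cube $Q$ there is $a\in[1,2]$ such that $aQ$ is regular. To see this, apply the one-dimensional weak type maximal inequality to the image of $\mu|_{4Q}$ under the distance from the centre of $Q$.

Let $\Phi>0$ be $1$-Lipschitz and $0<\kappa\le1/100$. The Whitney construction gives a partition of unity $(\psi_W)$, indexed by cubes, with the following properties. We have $0\le\psi_W\le\chi_W$, the Lipschitz constant of $\psi_W$ is at most $C_1/\ell(W)$, the cubes $2W$ have bounded overlap, and $c\kappa\Phi\le\ell(W)\le\kappa\Phi$ on $2W$. All these constants depend only on $n$, and we may take $C_1\ge2$. We call this a \emph{$(\Phi,\kappa)$ partition}.

\section{A single range of scales}
A \emph{cell} is a pair $(w,Q)$, where $0\le w\le\chi_Q$, the Lipschitz constant of $w$ is at most $2C_1/\ell(Q)$, and the mass $|w|:=\int w\,d\mu$ is positive. We write $\ave{b}_w=|w|^{-1}\int bw\,d\mu$. The quantity to be controlled is
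\[
H(x;t,t')=\sup_{t<u<u'\le t'}\Big|\int_{u<|x-y|\le u'}K(x,y)\,d\mu(y)\Big|,
\]
understood as zero if $t\ge t'$. It is subadditive over adjacent intervals of scales, and $H(x;t,t')\lesssim1+\log(t'/t)$ for $t<t'$.

\begin{prop}\label{step}
Let $(w,Q)$ be a cell, $0<t_0<\ell(Q)$ and $0<\kappa\le1/100$. Let $b_1,b_2\in L^1(\mu)$ satisfy $|\ave{b_i}_w|\ge1/2$. Then there is a finite family of cells $(w',Q')$, called the children of $(w,Q)$, with the following properties.
\begin{itemize}
\item[(i)] We have $\sum w'=w$ and $\ell(Q')\le\ell(Q)$. The cubes $2Q'$ lie in $2Q$ and have bounded overlap.
\item[(ii)] The children above the scale $t_0$ satisfy
\[
\sum_{\ell(Q')>t_0}|w'|\lesssim\sum_{i=1}^2\Big(\sum_{w'}|\ave{b_i}_{w'}-\ave{b_i}_w|\,|w'|+\kappa\int|b_i|w\,d\mu\Big).
\]
\item[(iii)] For every $L\ge1$ there is a set $E$ with
\[
\int_Ew\,d\mu\lesssim\frac1L\int(|b_1|+|b_2|+\T b_1+\T^*b_2)w\,d\mu,
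\]
such that $w(x)H(x;\ell(Q'),\ell(Q))\lesssim L^2+\log(1/\kappa)$ for $x\in Q'\setminus E$.
\end{itemize}
\end{prop}

The proof takes up this section. Put $\nu=w\mu$ and $f_i=b_i/\ave{b_i}_w-1$. Then $\int f_i\,d\nu=0$ and $\int|f_i|\,d\nu\le4\int|b_i|\,d\nu$.

\subsection{The stopping scale}
For a positive function $\Phi$ and an open set $R$, let
\[
\Gamma(\Phi,R)=\sum_{i=1}^2\sup\Big\{\Big|\int f_i\phi\,d\nu\Big|:\ \phi\text{ Lipschitz},\ |\phi|\le\chi_R,\ |\nabla\phi|\le1/\Phi\Big\}.
\]
This depends only on $\Phi|_R$, and it decreases when $\Phi$ increases. The small number $\eta>0$ below will be fixed in terms of the data.

\begin{lem}\label{stop}
There is a $1$-Lipschitz function $\Phi\ge t_0$ such that
\begin{gather}
\Gamma(\Phi,R)\le\eta\nu(6R)\quad\text{for all cubes }R\text{ with }\ell(R)\ge4\inf_R\Phi,\label{above}\\
\nu(\{\Phi>t_0\})\le\eta^{-1}\Gamma(\Phi/2,\R^n).\label{below}
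\end{gather}
\end{lem}

\begin{proof}
Let $t_k=2^kt_0$. We start from a large $k_*$ and $\Theta_{k_*}=0$, and proceed downwards. Given $\Theta_k$ with $k\ge1$, let $\mathcal R_k$ consist of the cubes $R$ with $\ell(R)\ge2t_k$ and
\[
\Gamma(\max(\Theta_k,t_{k-1}),R)>\eta\nu(6R).
\]
Let $\Theta_{k-1}$ be the supremum of $\Theta_k$ and the functions $t_k-d(\cdot,R)$, $R\in\mathcal R_k$. Put $\Phi_k=\max(\Theta_k,t_k)$ and $\Phi=\Phi_0$. Then $\Phi_{k-1}\le\Phi_k$, and $\Phi=\Phi_k$ on every $R\in\mathcal R_k$. Since $f_i$ has mean zero and $\nu$ lives on $Q$, the family $\mathcal R_{k_*}$ is empty if $k_*$ is large.

Let $R$ be as in \eqref{above}. Let $k$ be the largest index with $R\in\mathcal R_k$, or $k=0$ if there is none. Then $\Phi=\Phi_k\ge\max(\Theta_{k+1},t_k)$ on $R$, so $\ell(R)\ge2t_{k+1}$. As $R\notin\mathcal R_{k+1}$, we obtain \eqref{above}.

The set $\{\Phi>t_0\}$ is covered by the cubes $2R$ with $R\in\bigcup_k\mathcal R_k$. If $R\in\mathcal R_k$, then $\Phi/2\le\max(\Theta_k,t_{k-1})$, and hence $\Gamma(\Phi/2,R)>\eta\nu(6R)$. By Vitali's lemma, a compact subset of $\{\Phi>t_0\}$ is covered by finitely many such cubes $6R$ with the cubes $2R$ disjoint. Adding their functions $\phi$ with suitable phases gives \eqref{below}.
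\end{proof}

The children are the pairs $(w\psi_W,W)$ of positive mass, where $(\psi_W)$ is a $(\min(\Phi,\ell(Q)),\kappa)$ partition. They are cells, and (i) holds. If $\ell(W)>t_0$, then $W\subset\{\Phi>t_0\}$. A function $\phi$ admissible for $\Gamma(\Phi/2,\R^n)$ has oscillation $\lesssim\kappa$ on each $W$, so
\[
\Big|\int f_i\phi\,d\nu\Big|\lesssim\sum_W\Big|\int f_i\psi_W\,d\nu\Big|+\kappa\int|f_i|\,d\nu.
\]
Thus (ii) follows from \eqref{below}.

\subsection{Averaging at the stopping scale}
Let $(\psi_V)$ be a $(\Phi,1/100)$ partition. Let $c_{i,V}$ be the mean of $f_i$ with respect to $\psi_V\nu$, or zero if this measure vanishes. Put
\[
g_i=\sum_Vc_{i,V}\psi_V,\qquad h_{i,V}=(f_i-c_{i,V})\psi_V.
\]
Suppose that $\ell(R)\ge2\inf_R\Phi$. Then every $V$ meeting $2R$ lies in $3R$. We use \eqref{above} for $3R$, with $\phi$ a fixed multiple of a sum of these $\psi_V$ with unimodular coefficients. This gives
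\begin{equation}\label{gsmall}
\int_{2R}|g_i|\,d\nu\lesssim\eta\nu(18R),\qquad \ell(R)\ge2\inf_R\Phi.
\end{equation}

Let $t>\Phi(x)$. A cube $V$ containing a point within distance $t$ of $x$ lies in $Q(x,2t)$, and every other $V$ has $x\notin4V$. Consequently
\[
\T_{\Phi(x)}((f_1-g_1)w)(x)\lesssim M\Big(w\sum_V|h_{1,V}|\Big)(x)+\sum_V\chi_{(4V)^c}(x)|T(h_{1,V}w)(x)|.
\]
Since $\int h_{1,V}\,d\nu=0$, the last sum has $L^1(\mu)$ norm $\lesssim\int|f_1|\,d\nu$. The same holds for $T^*$ and $f_2$. Define
\[
G=\{x:\T_{\Phi(x)}((1+g_1)w)(x)+\T^*_{\Phi(x)}((1+g_2)w)(x)\le L\}.
\]
We have $1+g_i=b_i/\ave{b_i}_w-(f_i-g_i)$. Hence \eqref{cut} and the weak type of $M$ give
\begin{equation}\label{gc}
\nu(G^c)\lesssim\frac1L\int(|b_1|+|b_2|+\T b_1+\T^*b_2)\,d\nu.
\end{equation}

\subsection{Suppression}
\begin{lem}\label{supp}
If $\eta$ is small enough, then $\int_G(\T_{\Phi(x)}w(x))^2\,d\nu(x)\lesssim L^2|w|$.
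\end{lem}

\begin{proof}
We may assume that $G\ne\emptyset$. The function $\Psi(x)=\inf_{y\in G}(\Phi(y)+|x-y|)$ is $1$-Lipschitz, satisfies $\Psi\ge\Phi$, and equals $\Phi$ on $G$. Fix a Lipschitz function $\vartheta$ with $\chi_{[1/3,\infty)}\le\vartheta\le\chi_{(1/6,\infty)}$. Let $S$ be the integral operator on $L^2(\nu)$ with the kernel
\[
K(x,y)\,\vartheta\Big(\frac{|x-y|}{\Psi(x)+\Psi(y)}\Big).
\]
The second factor has gradient $\lesssim1/|x-y|$, so this kernel is standard. It vanishes for $|x-y|\le\Psi(x)/6$ and equals $K$ for $|x-y|\ge\Psi(x)$. In particular $N'=\|S\|+1$ is finite. Given $x$, choose $y\in G$ with $\Phi(y)+|x-y|\le2\Psi(x)$. By \eqref{move},
\[
S_\#(1+g_1)(x)\lesssim\T_{\Psi(x)}((1+g_1)w)(x)\lesssim\T_{2\Psi(x)}((1+g_1)w)(y)\le L.
\]

Let $R=Q(x_0,r)$. If $\ell(R)<2\inf_R\Phi$, then $|(S-S_r)1|\lesssim1$ on $R$ by the size estimate. Otherwise we have on $R$ that
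\[
|(S-S_r)1|\lesssim L+\min\big(S_\#(g_1\chi_{2R}),S_\#\chi_{2R}\big).
\]
By Theorem \ref{hlyy} and \eqref{gsmall}, the set where $S_\#(g_1\chi_{2R})>\eta^{1/2}N'$ has $\nu$-measure $\lesssim\eta^{1/2}\nu(18R)$. On that set we use H\"older's inequality and the $L^4$ bound for $S_\#\chi_{2R}$. The result is
\[
\int_R|(S-S_r)1|^2\,d\nu\lesssim(L+\eta^{1/8}N')^2\nu(18R).
\]
The same holds for $S^*$. Lemma \ref{t1} gives $N'\lesssim L+\eta^{1/8}N'$, and we fix $\eta$ so that $N'\lesssim L$ follows. On $G$ we have $\T_{\Phi(x)}w(x)\le S_\#1(x)+1$, so Theorem \ref{hlyy} finishes the proof.
\end{proof}

Let $E$ be the union of $G^c$ and $\{x:\T_{\Phi(x)}w(x)>L^2\}$. By \eqref{gc} and Lemma \ref{supp}, it has the measure required in (iii). The Lipschitz bound for $w$ gives
\[
w(x)H(x;\Phi(x),\ell(Q))\lesssim\T_{\Phi(x)}w(x)+1.
\]
For $x\in Q'$ we have $\ell(Q')\gtrsim\kappa\min(\Phi(x),\ell(Q))$, so the remaining scales contribute $\lesssim\log(1/\kappa)$. This proves (iii) and Proposition \ref{step}.

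\section{Testing with the dual exponents}
\begin{prop}\label{dualtb}
Let $1<p,q<\infty$. Suppose that every regular cube $Q$ carries an $L^p$ test function $b^1_Q$ and an $L^q$ test function $b^2_Q$, with constant $B$, such that
\[
\|\chi_{2Q}Tb^1_Q\|_{q'}\le\Lambda\mu(Q)^{1/q'},\qquad\|\chi_{2Q}T^*b^2_Q\|_{p'}\le\Lambda\mu(Q)^{1/p'}.
\]
Suppose also that $T$ has a bounded kernel, or that all the test functions belong to $L^2(\mu)$. Then $\|T\|\lesssim\Lambda+1$.
\end{prop}

Dividing $T$ by $\Lambda+1$, we assume in this section that the hypotheses hold with $\Lambda=1$. The next three lemmata have symmetric versions for $T^*$.

\subsection{Test functions for cells}
\begin{lem}\label{cotlar}
For every regular cube $Q$ and Borel set $E$ we have $\int_E\T b^1_Q\,d\mu\lesssim\mu(E)+\mu(Q)$.
\end{lem}

\begin{proof}
Put $f=b^1_Q$. Outside $2Q$ we have $|Tf|\lesssim M\chi_Q$, so $\|Tf\|_{q'}\lesssim\mu(Q)^{1/q'}$. Fix $x$ in the support of $\mu$ and $t>0$. Since $\beta_0\ge2C_\lambda^3$, there is a first $k\ge0$ such that $Q(x,8^kt)$ is doubling, and $\mu(Q(x,8^jt))\le2^{j-k}\lambda(x,8^jt)$ for $0\le j\le k$. Let $R$ be a regular dilate of $Q(x,8^kt)$ by a factor in $[1,2]$. The kernel estimates give
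\[
|T_tf(x)-T(f\chi_{(2R)^c})(z)|\lesssim Mf(x),\qquad z\in R.
\]
We integrate against $b^2_R$. By the last hypothesis of Proposition \ref{dualtb},
\[
\ave{T(f\chi_{(2R)^c}),b^2_R}=\ave{Tf,b^2_R}-\ave{f\chi_{2R},T^*b^2_R}.
\]
H\"older's inequality now yields $\T f\lesssim M_{q'}(Tf)+M_pf$. Hence $\mu(\{\T f>u\})\lesssim u^{-\min(p,q')}\mu(Q)$ for $u\ge1$, which implies the claim.
\end{proof}

\begin{lem}\label{renew}
Let $A\ge1$, and let $(w,Q)$ be a cell with $|w|\ge\mu(2Q)/A$. There is $b\in L^1(\mu)$ with
\[
\ave{b}_w=1,\qquad\ave{|b|^p}_w\lesssim1,\qquad\ave{\T b}_w\lesssim_A1.
\]
The constant in the second estimate does not depend on $A$.
\end{lem}

\begin{proof}
Take a grid of cubes of side $c\ell(Q)/A$ whose boundaries have measure zero. Keep the cubes $P$ which contain a point where $w\ge1/(2A)$, and let $w_P$ be the value of $w$ at such a point. There are $\lesssim_A1$ of them. If $c$ is small in terms of the data, then $|w-w_P|\le w_P/(2B)$ on $8P$. The set $\{w<1/(2A)\}$ carries at most half of $|w|$. Therefore
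\[
\sum_Pw_P\mu(P)\ge|w|/3,\qquad\sum_Pw_P\mu(8P)\le2\cdot9^n|w|.
\]
By the choice of $\beta_0$, the doubling cubes contribute at least $|w|/6$ to the first sum. For each of them take a regular $P'$ with $P\subset P'\subset2P$, and let $\tilde b=\sum b^1_{P'}$. Then $\operatorname{Re}\int b^1_{P'}w\,d\mu\ge w_P\mu(P')/2$, so $|\ave{\tilde b}_w|\ge1/12$. Bounded overlap gives $\ave{|\tilde b|^p}_w\lesssim1$, and Lemma \ref{cotlar} gives $\ave{\T\tilde b}_w\lesssim_A1$. Take $b=\tilde b/\ave{\tilde b}_w$.
\end{proof}

\subsection{The tree of cells}
\begin{lem}\label{tree}
For every $\epsilon>0$ there is $C_\epsilon$, depending only on $\epsilon$ and the data, such that for all cubes $Q_0$ and all $t_0>0$,
\[
\mu(\{x\in Q_0:H(x;t_0,\ell(Q_0))>C_\epsilon\})\le3\epsilon\mu(4Q_0).
\]
\end{lem}

\begin{proof}
We may assume that $\mu(Q_0)>0$ and $t_0<\ell(Q_0)$. The parameters $D,\kappa,A,L$ will be chosen in this order. Start from a cell $(w_0,2Q_0)$ with $w_0=1$ on $Q_0$. Call a cell $(w,Q)$ \emph{terminal} if $\ell(Q)\le t_0$, and \emph{light} if $|w|<\mu(2Q)/A$. Call it \emph{active} if it is neither and its depth is less than $D$.

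Each active cell receives two functions $b_1,b_2$, and is then split by Proposition \ref{step}. It inherits $b_i$ from its parent if this function has $|\ave{b_i}_w|\ge1/2$. Otherwise, and at the root, a new $b_i$ is provided by Lemma \ref{renew} or its version for $T^*$. We then say that $b_i$ is \emph{born} at $w$.

It helps to view the tree probabilistically. Choose $x$ according to $w_0\mu$, and move from an active cell $w$ to its child $w'$ with probability $w'(x)/w(x)$. The event that $w$ is visited and $x\in E$ has measure $\int_Ew\,d\mu$. If $b_1$ is born at $w$, its averages over the later cells form a martingale. It starts from $1$ and has $L^p$ norm $\lesssim1$. Stop it when its modulus first falls below $1/2$. By H\"older's inequality, this never happens with probability at least $c\gtrsim1$. The same holds for $b_2$. Summing a geometric series, we get
\begin{equation}\label{births}
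\sum_{w\text{ a place of birth}}|w|\lesssim|w_0|.
\end{equation}

Let $\pi_k$ be the total mass of the non-terminal cells of depth $k$; it decreases with $k$. By the Cauchy--Schwarz and Burkholder inequalities, the expected sum of the absolute increments of each martingale is $\lesssim D^{1/2}$. Summing Proposition \ref{step}(ii) over the active cells, and using \eqref{births}, we find
\[
D\pi_D\le\sum_{k=1}^D\pi_k\lesssim(D^{1/2}+\kappa D)|w_0|.
\]
The constant does not depend on $A$. Fix $D$ and $\kappa$ so that $\pi_D\le\epsilon|w_0|$.

By Proposition \ref{step}(i), the sum of $\mu(2Q)$ over all cells is $\lesssim_D\mu(4Q_0)$. Consider the event that we visit a light cell, or a cell with $w(x)<1/A$. Its measure is at most $2A^{-1}\sum\mu(2Q)$. Fix $A$ so that this is at most $\epsilon\mu(4Q_0)$.

Finally, consider the event that $x$ lies in the set $E$ of Proposition \ref{step}(iii) for some visited active cell. By Lemma \ref{renew} and \eqref{births}, its measure is $\lesssim_A DL^{-1}|w_0|$. Fix $L$ so that this is at most $\epsilon|w_0|$.

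Outside these three events we reach a terminal cell in at most $D$ steps. Each step contributes $\lesssim A(L^2+\log(1/\kappa))$ to $H(x;t_0,\ell(Q_0))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dualtb}]
Put $N=\|T\|+1$. On $Q=Q(x_0,r)$ we have $H(\cdot\,;t_0,r)\le2T_\#\chi_{2Q}$. Lemma \ref{tree} and the $L^4$ bound for $T_\#$ give
\[
\int_QH(x;t_0,r)^2\,d\mu(x)\lesssim(C_\epsilon+\epsilon^{1/4}N)^2\mu(4Q),
\]
and likewise for $T^*$. Let $S$ be $T$ with its kernel smoothly truncated at small and large distances. Then $(S-S_r)1$ is an average of integrals over annuli, so it is dominated by $H(\cdot\,;t_0,r)$ for small $t_0$. Lemma \ref{t1} gives $\|S\|\lesssim C_\epsilon+\epsilon^{1/4}N$, where we take $C_\epsilon\ge1$.

Let $T^0$ be a weak limit of these truncations. It obeys the same bound and has the kernel $K$. Hence $T-T^0$ is multiplication by a bounded function $m$. For a regular cube $Q$, the hypothesis and Theorem \ref{hlyy} give
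\[
\Big|\int mb^1_Q\,d\mu\Big|\le\int_Q(|Tb^1_Q|+|T^0b^1_Q|)\,d\mu\lesssim(\|T^0\|+1)\mu(Q).
\]
Shrinking such cubes to an $L^{p'}$ Lebesgue point of $m$ at their centre, we get $\|m\|_\infty\lesssim\|T^0\|+1$. Thus $N\lesssim C_\epsilon+\epsilon^{1/4}N$, and a small $\epsilon$ completes the proof.
\end{proof}

\section{Improving the test functions}
\subsection{From a bound in measure to a bound in $L^p$}
\begin{prop}\label{split}
For every $\epsilon>0$ there is $\epsilon_1>0$, depending only on $\epsilon$ and the data, with the following property. Let $b$ be an $L^p$ test function on $Q$ with constant $B$. Let $\mu(E)\le\beta\mu(Q)$ and $\mu(E\cap\{|Tb|>\Lambda\})\le\epsilon_1\mu(Q)$. Then there is a bounded $L^p$ test function $\tilde b$ on $Q$, with constant $2B$, such that
\[
\|\chi_ET\tilde b\|_p\lesssim(\Lambda+\epsilon N)\mu(Q)^{1/p},\qquad N=\|T\|+1.
\]
The implicit constant does not depend on $\epsilon$.
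\end{prop}

\begin{proof}
Normalize $\mu(Q)=1$. Take $k\ge\epsilon^{-p}$ and levels $t_0<\dots<t_k$ with $B^pt_0^{1-p}\le1/2$. For some $j<k$ the function $v=b\chi_{\{t_j<|b|\le t_{j+1}\}}$ has $\|v\|_p\le\epsilon B$. Write $b=u+v+z$ with $u=b\chi_{\{|b|\le t_j\}}$. Then $|\int u\,d\mu|\ge1/2$ and $\|z\|_1\le B^pt_{j+1}^{1-p}$.

Let $F$ be the part of $E$ where $|Tb|>\Lambda$ or $|Tz|>\epsilon N$. By Theorem \ref{hlyy}, $\mu(F)\lesssim\epsilon_1+\epsilon^{-1}t_{j+1}^{1-p}$. If the levels increase fast enough and $\epsilon_1$ is small enough, then
\[
\|\chi_FTu\|_p\le\mu(F)^{1/(2p)}\|Tu\|_{2p}\lesssim\mu(F)^{1/(2p)}t_jN\le\epsilon N.
\]
On $E\setminus F$ we have $|Tu|\le\Lambda+\epsilon N+|Tv|$, and $\|Tv\|_p\lesssim\epsilon N$. Take $\tilde b=u/\int u\,d\mu$.
\end{proof}

\subsection{From $L^p$ to $L^2$ for the Cauchy transform}
\begin{prop}\label{vekua}
Let $T=\Ca_t$ be as in Theorem \ref{cauchy}, and let $1<p\le2$ and $\Lambda\ge1$. Suppose that $b$ is a bounded $L^p$ test function on $Q$ with $\|\chi_QTb\|_p\le\Lambda\mu(Q)^{1/p}$. Then there is an $L^2$ test function $f$ on $Q$, with constant $\lesssim1$, such that $\|\chi_QTf\|_2\lesssim\Lambda\mu(Q)^{1/2}$.
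\end{prop}

\begin{proof}
Assume first that $t>0$, and that $\mu(Q)>0$. Put $\rho=(\chi_Q\mu)*\varphi_t$ and $Pg=(\pi z)^{-1}*(g\rho)$, so that $\bar\partial Pg=g\rho$. The operator $P$ is bounded and antisymmetric on $L^2(\rho)$. For $g$ vanishing outside $Q$, define $g^\circ$ by $g^\circ\rho=(g\mu)*\varphi_t$. The map $g\mapsto g^\circ$ is a contraction from $L^p(\mu)$ to $L^p(\rho)$, and likewise for $L^2$. The kernel estimates give
\begin{equation}\label{compare}
|Pg^\circ(x+y)-Tg(x)|\lesssim Mg(x),\qquad|y|\le t.
\end{equation}
In particular $\|Pb^\circ\|_{L^p(\rho)}\lesssim\Lambda\mu(Q)^{1/p}$.

Antisymmetry gives $\int\bar\psi\,P\bar\psi\,\rho=0$ for every $\psi\in L^2(\rho)$. So the real Lax--Milgram theorem provides a solution of
\[
\psi=1+\Lambda^{-1}P\bar\psi,
\]
and this solution satisfies
\begin{equation}\label{energy}
\int\bar\psi\rho=\int|\psi|^2\rho\le\mu(Q).
\end{equation}
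The equation extends $\psi$ to $\C$. The extension lies in $W^{1,2}_{\rm loc}\subset L^4_{\rm loc}$, and is therefore continuous by another use of the equation. Let $u=\bar\psi/\psi$, with $u=1$ where $\psi=0$, and put $v=\Lambda^{-1}Pu$. Then $\psi e^{-v}$ is entire and tends to $1$ at infinity. Thus $\psi=e^v$.

Let $\tau=2/p'$. By Liouville's theorem, $e^{\tau v}=1+\tau\Lambda^{-1}P(ue^{\tau v})$. Integrating against $b^\circ\rho$ gives
\[
\mu(Q)=\int e^{\tau v}\big(b^\circ+\tau\Lambda^{-1}uPb^\circ\big)\rho\lesssim\mu(Q)^{1/p}\Big(\int|\psi|^2\rho\Big)^{1/p'}.
\]
Hence the integrals in \eqref{energy} are $\gtrsim\mu(Q)$.

Put $f_0=\chi_Q(\bar\psi*\varphi_t)$. Then $\int f_0\,d\mu=\int\bar\psi\rho$ and $\|f_0\|_2\le\mu(Q)^{1/2}$. Let $g\in L^2(\mu)$ vanish outside $Q$. By antisymmetry and \eqref{compare},
\[
\ave{Tf_0,g}=-\ave{f_0,Tg}=\int g^\circ\,P\bar\psi\,\rho+O(\mu(Q)^{1/2}\|g\|_2).
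\]
Since $P\bar\psi=\Lambda(\psi-1)$, we get $\|\chi_QTf_0\|_2\lesssim\Lambda\mu(Q)^{1/2}$. A multiple of $f_0$ is the required function.

If $t=0$, the hypothesis holds for $\Ca_u$ with $2\Lambda$ when $u>0$ is small. Take a weak limit of the resulting test functions as $u\to0$, and use antisymmetry and the strong convergence of $\Ca_u$.
\end{proof}

\section{The counterexample}
In this section $\mu$ is the Lebesgue measure and $1/p+1/q>1$, so that $p<q'$. Fix $r\in[p,q')$ and $s\in[q,\infty)$. Implicit constants may also depend on $r$ and $s$.

\begin{prop}\label{example}
There are $\delta>0$ and $B,C<\infty$ with the following property. For every $\eta\in(0,1)$ there is a $(p,q)$ system with constant $B$, and there are Calder\'on--Zygmund operators $T$ and $T'$ of norm at least $\delta$, such that
\begin{gather*}
\|Tb^1_Q\|_\infty+\|T^*b^2_Q\|_\infty\le C\eta,\\
|Q|^{-1/r}\|\chi_{2Q}T'b^1_Q\|_r+|Q|^{-1/s}\|\chi_{2Q}(T')^*b^2_Q\|_s\le C\eta
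\end{gather*}
for all cubes $Q$. Both operators have $\alpha=1$ and kernel constant at most $C\eta$, and $T'$ has a bounded kernel.
\end{prop}

The operator is built in stages, which are alternately paraproducts and transposed paraproducts. The symbol of each stage is a random walk that usually returns to zero. When it fails to return, the error in $Tb$ is cancelled during the next stage, at the price of enlarging $b$.

\subsection{Parameters and cubes}
Choose $\tilde p>p$ and $\tilde q>q$ with $\gamma:=1/\tilde p+1/\tilde q-1>0$ and $r<\tilde q'$. Then choose $\theta<1$ larger than $p/\tilde p$, $q/\tilde q$ and $r/\tilde q'$. For a small $\delta>0$ put
\[
R_j=\begin{cases}\delta^{-2/\tilde p},&j\text{ even},\\ \delta^{-2/\tilde q},&j\text{ odd},\end{cases}
\qquad\sigma_0=1,\qquad\sigma_{j+1}=\frac{\sigma_j}{\delta R_j}.
\]
Then $\sigma_{j+2}=\delta^{2\gamma}\sigma_j\le\sigma_j/4$. We shall fix $\delta$ first, independently of $\eta$. Next we choose large integers $\nu_0,\nu_1,\dots$ in turn, and last of all integers $L_j\ge2$. The estimates below are uniform in the $L_j$.

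Let $\mathcal D_0$ be the grid of dyadic unit cubes. The indices $k\ge0$ are grouped into consecutive \emph{stages} $j=0,1,\dots$, where stage $j$ has $\nu_j+\nu_j^2$ indices. The first $\nu_j$ of them form its \emph{first phase}, and the rest its \emph{second phase}. For $k$ in stage $j$, the grid $\mathcal D_{k+1}$ is obtained from $\mathcal D_k$ by dividing the side length by $2^{L_j}$. Let $E_k$ be the averaging operator of $\mathcal D_k$, and let $\E_j=E_k$ for the first index $k$ of stage $j$.

Let $h^0$ and $\phi^0$ be the piecewise affine functions on $[0,1]$ whose values at $0,\frac14,\frac12,\frac34,1$ are $0,-1,2,-1,0$ and $0,1,2,1,0$, respectively. Their integrals are $0$ and $1$. On every cube of $\mathcal D_k$, let $h_k$ and $\phi_k$ be the rescaled copies of $\prod_ih^0(x_i)$ and $\prod_i\phi^0(x_i)$. Put
\[
\xi_k=E_{k+1}h_k,\qquad\zeta_k=E_{k+1}\phi_k.
\]
On a unit cube, the pairs $(\xi_k,\zeta_k)$ are independent and uniformly bounded, with means $0$ and $1$. The variance $v_j$ of $\xi_k$ depends only on the stage and is comparable to $1$.

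Let $l>k$. On a cube of $\mathcal D_l$, the functions $h_k$ and $\phi_k$ are affine in each variable. The functions $h_l$ and $\xi_l$ have mean zero there, and are even in each variable about the centre. Hence
\begin{equation}\label{orth}
E_l(h_kh_l)=E_l(h_k\xi_l)=E_l(\phi_k\xi_l)=0,\qquad l>k.
\end{equation}

\subsection{The random walks}
In stage $j$ put $\omega_k=(v_j\nu_j)^{-1/2}\xi_k$, and let $Z_j$ be the sum of the $\omega_k$ over the first phase. Each moment of $Z_j$, and of any part of this sum, is bounded uniformly.

The stage begins with a function $\tau_j=\E_j\tau_j\in(0,\delta]$, where $\tau_0=\delta$. A walk $W$ starts from $0$ and takes the steps $\tau_j\omega_k$. It takes all the steps of the first phase. In the second phase it continues as long as $0<W\operatorname{sgn}Z_j<1$, and then stays put. Let $W_j$ be its value at the end of the stage. Let $W_j^*$ be the largest value of $|W|$ from the end of the first phase on. We set
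\[
m_j=\min(1,\max(\tau_j,W_j^*)),\qquad\tau_{j+1}=\delta m_j,\qquad Y_j=W_j\chi_{\{m_j=1\}}.
\]
Note that $\tau_j\ge\delta^{j+1}$. For $k$ in stage $j$, let $W_{j,k}$ be the sum of the steps taken in this stage with index at least $k$.

\begin{lem}\label{walk}
Let $1\le t<\infty$. The following hold, with constants independent of $\delta$ and the $\nu_j$.
\begin{itemize}
\item[(i)] $\E_j[(1+|Z_j|)^tm_j^\theta]\lesssim_t\tau_j^\theta$.
\item[(ii)] $E_k|W_{j,k}/m_j|^t\lesssim_t1$, and $|Y_j|\lesssim(1+|Z_j|)\chi_{\{m_j=1\}}$.
\item[(iii)] For fixed $\delta$ and $j$, $\E_j|W_j-Y_j|^t\to0$ uniformly as $\nu_j\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Condition on the first phase. In the second phase, $W\operatorname{sgn}Z_j+C\tau_j$ is a non-negative martingale. So $W_j^*>y$ has probability $\lesssim\tau_j(1+|Z_j|)/y$. Since $\theta<1$, this gives (i).

The first phase contributes $\tau_jZ'$ to $W_{j,k}$, where $Z'$ is a part of the sum $Z_j$ and $\tau_j\le m_j$. If any step is taken in the second phase, then $W_j^*\lesssim m_j$. So this phase contributes $\lesssim m_j$, and (ii) follows.

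If $m_j<1$, there are two possibilities. Either the walk has stopped on reaching or crossing zero, and then $|W_j|\lesssim\nu_j^{-1/2}$. Or it has taken all $\nu_j^2$ steps of the second phase, and $|W_j|<1$. The increment over the second phase is bounded, and each step has variance $\tau_j^2/\nu_j$. Hence the second possibility has probability $\lesssim(\tau_j^2\nu_j)^{-1}$. This proves (iii).
\end{proof}

\subsection{The operator}
For $k$ in stage $j$, let $\alpha_k=\sigma_j\tau_j(v_j\nu_j)^{-1/2}$ where step $k$ is taken, and $\alpha_k=0$ elsewhere. Then $\alpha_k$ is constant on the cubes of $\mathcal D_k$, and the sum of $\alpha_k\xi_k$ over stage $j$ is $\sigma_jW_j$. We take $\nu_j$ so large that $\alpha_k\le\eta\min(1,\sigma_j)$. Define
\[
A_kf=\begin{cases}\alpha_kh_kE_k(\phi_kf),&j\text{ even},\\ \alpha_k\phi_kE_k(h_kf),&j\text{ odd}.\end{cases}
\]
Let $T^{(j)}$ be the sum of the $A_k$ over stage $j$, and let $T=\sum_jT^{(j)}$. Passing to $T^*$ interchanges the two parities.

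Let $\ell_k$ be the side length in $\mathcal D_k$. The kernel of $A_k$ vanishes for $|x-y|\ge\ell_k$. Its size is $\lesssim\|\alpha_k\|_\infty\ell_k^{-n}$, and its Lipschitz constant is $\lesssim\|\alpha_k\|_\infty\ell_k^{-n-1}$. So any sum of the $A_k$ has a standard kernel, with $\alpha=1$ and constant $\lesssim\sup\|\alpha_k\|_\infty\le\eta$.

By Lemma \ref{walk}(ii), we have $E_k\sum_{l\ge k}\alpha_l^2\lesssim\sigma_j^2$, the sum being taken within stage $j$. The orthogonality \eqref{orth} and Carleson's embedding theorem give $\|T^{(j)}\|\lesssim\sigma_j$. By Theorem \ref{hlyy}, applied to $T^{(j)}/\sigma_j$, the same bound holds on $L^t$ for $1<t<\infty$. Thus the series for $T$ converges in operator norm on each $L^t$.

The function $T\chi_{[0,1)^n}$ is an orthogonal sum of terms $\alpha_kh_k$ on $[0,1)^n$. The first phase of stage $0$ alone has $L^2$ norm at least $\delta$. Hence $T$ and all its partial sums $\sum_{j\le J}T^{(j)}$ have norm at least $\delta$.

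\subsection{The test functions}
Fix an index $k_0$, in stage $j_0$ say. In this subsection $\|\cdot\|_t$ is the normalized $L^t$ norm on an arbitrary cube of $\mathcal D_{k_0}$. We define functions $a_j,b_j$ for $j>j_0$. Put $b_{j_0+1}=1$. Put $a_{j_0+1}=\sigma_{j_0}W_{j_0,k_0}$ if $j_0$ is even, and $a_{j_0+1}=0$ if it is odd. Then let
\begin{align*}
b_{j+1}&=b_j,& a_{j+1}&=a_j+\sigma_jb_jW_j&&(j\text{ even}),\\
b_{j+1}&=b_j-\frac{a_j}{\sigma_j\tau_j}Z_j,& a_{j+1}&=a_j\Big(1-\frac1{\nu_j}\sum\zeta_k\Big)&&(j\text{ odd}),
\end{align*}
where the sum is over the first phase of stage $j$.

The functions $a_j$ and $b_j$ are bounded in terms of $\delta$ and $\nu_0,\dots,\nu_{j-1}$, uniformly in $k_0$. The last bracket above tends to zero in every $L^t$, $t<\infty$, as $\nu_j\to\infty$. For even $j>j_0$, write
\[
a_{j+1}=\sigma_jb_jY_j+e_j,\qquad e_j=a_j+\sigma_jb_j(W_j-Y_j).
\]
By Lemma \ref{walk}(iii), we can let the $\nu_j$ grow so fast that
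\begin{equation}\label{errors}
\|a_j\|_t+\|e_j\|_t\le4^{-j}\min(1,\sigma_{j+1}\delta^{j+2}),\qquad j>j_0\text{ even},
\end{equation}
for all $k_0$ and all $t\le\max(r,s)$. We impose the same requirement on the construction with the parities interchanged.

\begin{lem}\label{moments}
If $\delta$ is small enough, then $b_j$ converges in $L^p$ to a function $b$ with $E_{k_0}b=1$ and $\|b\|_p\lesssim_\delta1$. Moreover, $\|a_j\|_r\lesssim_\delta2^{-j}$ for all $j>j_0$.
\end{lem}

\begin{proof}
Let $t\in\{p,r\}$ and $R=\delta^{-2/\tilde p}$. For the first even index $j_1>j_0$, Lemma \ref{walk}(ii) gives $\|b_{j_1}\|_t\lesssim R$. For even $j\ge j_1$ we have
\[
b_{j+2}=b_j(1-RY_jZ_{j+1})-\frac{e_j}{\sigma_{j+1}\tau_{j+1}}Z_{j+1}.
\]
The last term has norm $\lesssim4^{-j}$ by \eqref{errors}. Put $V_j=\|b_j\tau_j^{\theta/t}\|_t$. Since $\chi_{\{m_j=1\}}\le m_j^\theta$, Lemma \ref{walk} gives $\|b_jY_j\|_t\lesssim V_j$. Therefore
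\begin{equation}\label{incr}
\|b_{j+2}-b_j\|_t\lesssim RV_j+4^{-j},\qquad\|a_{j+1}\|_t\lesssim\sigma_jV_j+4^{-j}.
\end{equation}
Also $|1-RY_jZ_{j+1}|\lesssim R(1+|Z_j|)(1+|Z_{j+1}|)$. Using Lemma \ref{walk}(i) first in stage $j+1$ and then in stage $j$, we get
\[
V_{j+2}\le CR\delta^{2\theta/t}V_j+C4^{-j},
\]
with $C$ independent of $\delta$.

For $t=p$ the coefficient of $V_j$ is $C\delta^{2(\theta/p-1/\tilde p)}$, which is at most $1/2$ for small $\delta$. So $\sum V_j\lesssim_\delta1$, and \eqref{incr} gives the first assertion.

For $t=r$ we multiply by $\sigma_{j+2}=\delta^{2\gamma}\sigma_j$. The coefficient of $\sigma_jV_j$ is then $C\delta^{2(\theta/r-1/\tilde q')}$, which is at most $1/4$ for small $\delta$. As $\sigma_{j_1}V_{j_1}\lesssim_\delta2^{-j_1}$, we get $\sigma_jV_j\lesssim_\delta2^{-j}$. The second assertion follows from \eqref{errors} and \eqref{incr}, and from Lemma \ref{walk}(ii) for $a_{j_0+1}$.
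\end{proof}

We now compute $A_kb$ for $k\ge k_0$ in stage $j$, using \eqref{orth}. If $j$ is even, then $A_kb=\alpha_kh_kb_j$, where $b_{j_0}=1$. If $j>j_0$ is odd and $k$ is in the first phase, then
\[
A_kb=\alpha_k\phi_k\cdot\Big(-\frac{a_j}{\sigma_j\tau_j}\Big)(v_j\nu_j)^{-1/2}v_j=-\frac{a_j\phi_k}{\nu_j}.
\]
In the remaining cases $A_kb=0$. If $h_k,\phi_k$ are replaced here by $\xi_k,\zeta_k$, these terms add up exactly to the increments of $a_j$. In stage $j$ the replacement causes a uniform error of at most $C(\delta,\nu_0,\dots,\nu_j)2^{-L_j}$. We choose the $L_j$ so large that these errors sum to at most $\eta$. Then
\begin{equation}\label{partial}
\Big|\sum_{\substack{k\ge k_0\\ k\text{ before stage }j}}A_kb-a_j\Big|\le\eta,\qquad j>j_0.
\end{equation}

Interchanging the parities gives functions $b'$ and $a'_j$ for $T^*$. They satisfy \eqref{partial} with $A_k^*$, and \eqref{errors} for odd $j$. The case $t=p$ of the proof of Lemma \ref{moments}, with $q$ and $\tilde q$ in place of $p$ and $\tilde p$, gives $E_{k_0}b'=1$ and $\|b'\|_q\lesssim_\delta1$.

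\begin{proof}[Proof of Proposition \ref{example}]
Given $Q$, choose a dyadic cube $I\subset Q$ with $|I|\gtrsim|Q|$. Let $k_0$ be the first index with $\ell_{k_0}\le\ell(I)$. With the functions just constructed, put
\[
b^1_Q=\frac{|Q|}{|I|}\chi_Ib,\qquad b^2_Q=\frac{|Q|}{|I|}\chi_Ib'.
\]
These form a $(p,q)$ system whose constant does not depend on $\eta$. For $k\ge k_0$ we have $A_k(\chi_Ib)=\chi_IA_kb$, while
\[
\sum_{k<k_0}|A_k(\chi_Ib)|\lesssim\eta\sum_{k<k_0}\ell_k^{-n}\int_I|b|\lesssim_\delta\eta.
\]
Together with \eqref{partial}, this shows that
\[
\Big|\sum_{j\le J}T^{(j)}(\chi_Ib)-\chi_Ia_{J+1}\Big|\lesssim_\delta\eta
\]
almost everywhere on $\R^n$, where $a_{J+1}=0$ if $J<j_0$. The same holds for the transposes, with $b'$ and $a'_{J+1}$.

Let $J$ be even. On $I$, the normalized $L^r$ norm of $a_{J+1}$ is $\lesssim_\delta2^{-J}$, and the normalized $L^s$ norm of $a'_{J+1}$ is at most $4^{-J}$. Letting $J\to\infty$ gives the assertion about $T$. For $T'$ we take $\sum_{j\le J}T^{(j)}$ with $2^{-J}\le\eta$. This is a finite sum of the $A_k$, so it has a bounded kernel.
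\end{proof}

\section{Completion of the proofs}
As before, $N=\|T\|+1$.

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $\epsilon>0$, and let $\epsilon_1<1$ be as in Proposition \ref{split} for both $p$ and $q$. Put $\epsilon_0=\epsilon_1/2$ and $\tau=\epsilon_0/\beta$. Let $Q$ be regular. Then $(1+\tau)Q\setminus Q$ has measure at most $\epsilon_0\mu(Q)$. Outside $(1+\tau)Q$ the size estimate gives $|Tb^1_Q|+|T^*b^2_Q|\le C_\tau$.

So Proposition \ref{split} applies with $E=2Q$ and the level $\Lambda+C_\tau$. Since $q'\le p$ and $p'\le q$, the resulting bounded test functions satisfy the hypotheses of Proposition \ref{dualtb} with a constant $\lesssim\Lambda+C_\tau+\epsilon N$. Hence
\[
N\lesssim\Lambda+1+C_\tau+\epsilon N,
\]
with an implicit constant independent of $\epsilon$. We fix $\epsilon$ so that the last term can be absorbed.

(b) Take $T/(C\eta)$, with $T$ from Proposition \ref{example}, and let $\eta\to0$.
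\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
The first assertion follows from Proposition \ref{dualtb} and H\"older's inequality. For the second, we may assume by symmetry that $r<q'$. We may also increase $r$ and $s$, so that $p\le r<q'$ and $s\ge q$. Then a fixed multiple of $T'/\eta$, with $T'$ from Proposition \ref{example}, satisfies the hypotheses. Its norm tends to infinity as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
Since $T^*=-T$, only the functions $b^1_Q$ are needed, and we may assume that $p\le2$. Let $\epsilon>0$ and take $\epsilon_0=\epsilon_1$. Apply Proposition \ref{split} with $E=Q$, and then Proposition \ref{vekua}. On every cube we obtain an $L^2$ test function $f_Q$, with constant $\lesssim1$, such that
\[
\|\chi_QTf_Q\|_2\lesssim(\Lambda+1+\epsilon N)\mu(Q)^{1/2}.
\]
Chebyshev's inequality and Theorem \ref{main}(a), with both exponents equal to $2$, give $N\lesssim\Lambda+1+\epsilon N$. The constant does not depend on $\epsilon$, so a small $\epsilon$ yields $\|T\|\lesssim\Lambda+1$.
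\end{proof}

\end{document}
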